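\documentclass{llncs}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{cite,microtype}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\rd}[2]{\lfloor #1\rfloor_{#2}}

\title{Near-Quadratic Upper Bounds for\\ Adaptive Shortest Path Relaxation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
The Bellman--Ford algorithm does not need edge lengths to be added. It finds shortest paths, with $O(mn)$ edge evaluations, whenever each edge transforms distance labels by a nondecreasing function and no cycle can decrease a label. The faster algorithms known for negative lengths all depend on addition. We show that Bellman--Ford can be beaten in this full generality. When labels have $B$ bits, a deterministic adaptive relaxation algorithm finds all distances with $O(n^2B^2)$ black-box evaluations of the edge functions, or $O(n^2B)$ if the functions are strictly increasing or can be inverted. For dense graphs and logarithmic $B$, this replaces a cubic bound by one that is optimal up to logarithmic factors. The method also gives near-quadratic bounds for reachability queries in dynamic partial orders, as a function of the number of chains, and for a class of shortest path games whose graphs may contain negative cycles.
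\end{abstract}

\section{Introduction}

A relaxation algorithm for single-source shortest paths keeps a label $D[v]$ at each vertex. It relaxes an edge $e=u\to v$ by lowering $D[v]$ to $D[u]+\ell(e)$, if that is an improvement. The Bellman--Ford algorithm~\cite{Bel58,FF62,Moo59} makes $O(mn)$ relaxations on a graph with $m$ edges and $n$ vertices. Eppstein~\cite{Epp23} proved that this is optimal for dense graphs when the order of relaxations is fixed in advance, and asked whether it remains optimal for adaptive algorithms. He also pointed out the difficulty in posing this question. An algorithm that can read the lengths may solve the problem by unrelated means, and relax only the edges of the answer.

One way around this difficulty is to limit what the algorithm may observe. Another, which we follow, is to leave the algorithm unrestricted and to assume about the input only what relaxation itself uses. The correctness of Bellman--Ford does not depend on addition. We may replace $D[u]+\ell(e)$ by $f_e(D[u])$, where $f_e$ is any nondecreasing function, as long as no cycle returns a label smaller than the one it started with. Path problems of this kind have been studied for fifty years~\cite{Min76,Sob05}. They include currency exchange with fees and rounding but without arbitrage, and earliest arrival in a network whose sites have unsynchronized clocks. If the functions are black boxes, then evaluating an edge at one label gives only bounds on its values at other labels. There are no lengths to read off, and it makes sense to count evaluations.

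In this setting a label may improve $\Omega(n)$ times, and it would seem that each improvement must be passed along every outgoing edge, in case it is the last. We show that it need not be. Our algorithm evaluates edges at \emph{rounded-down} labels, to find out which improvements it can ignore. With $B$-bit labels it uses each edge of a dense graph at only $O(B)$ labels on average.

\subsection{Known Bounds}

For non-adaptive relaxation on complete graphs, Yen's ordering~\cite{Yen75} uses $\bigl(\tfrac12+o(1)\bigr)n^3$ steps, and randomization lowers the constant to $\tfrac13$~\cite{BE12}. Eppstein~\cite{Epp23} gave $\Omega(n^3)$ lower bounds for both cases, and Hu and Kozma~\cite{HK24} showed that $\tfrac12$ is the right deterministic constant. Atalig et al.~\cite{AHSZC24} extended the cubic lower bound to adaptive algorithms that may compare two labels, compare two lengths, or test whether a relaxation would succeed. Their bound holds for integer lengths of polynomial size.

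Much faster algorithms are known when lengths are added. For integer lengths that are at least $-W$, scaling~\cite{Gol95} led to the near-linear algorithm of Bernstein, Nanongkai, and Wulff-Nilsen~\cite{BNW22}. The best published bounds that we know are
\[
O\bigl((m+n\log\log n)\log(nW)\log n\log\log n\bigr)
\]
with randomization~\cite{LMR26} and $O\bigl((m+n\log\log n)\log(nW)\log^2 n\bigr)$ without it~\cite{Duo26}. For real lengths, Fineman~\cite{Fin24} first improved on $O(mn)$, and randomized time $n^{2+o(1)}$~\cite{LLZ26,KS26} and then $m^{1+o(1)}$~\cite{HLLZ26} followed. All of these methods reweight the graph by vertex potentials and then run Dijkstra's algorithm. They rely on an edge having the same length whatever the label of its tail.

For general edge functions, Dijkstra's algorithm still applies if $f_e(x)\ge x$ for all $e$ and $x$, as in time-dependent routing~\cite{Dre69}. Without this assumption, we know of no earlier worst-case bound better than $O(mn)$, even for labels of $O(\log n)$ bits.

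\subsection{New Upper Bounds}

All of our algorithms are deterministic. The first result below is the main one.
\begin{itemize}
\item For arbitrary nondecreasing edge functions on $B$-bit labels, with no negative cycle, all distances can be found with $O(n^2B^2)$ evaluations. The bound is $O(n^2B)$ if the functions are strictly increasing, or if their inverses can also be evaluated. Complete graphs require $\Omega(n^2)$ evaluations.
\item In an $N$-vertex acyclic graph covered by $w$ fixed paths, edges can be inserted and deleted in $O(\log N)$ time, with reachability queries in $O(w^2\log^2N)$ time. The previous structure for this problem has worst-case query time $O(w^3\log N)$~\cite{TDCEP24}.
\item For ordinary integer lengths, the algorithm takes $O(n^2\log(nW)\log\log n)$ time. On dense graphs this improves the randomized bound quoted above by a factor of $\log n$, without using any graph decomposition.
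\item The main result extends to graphs in which some vertices take a maximum in place of a minimum. It solves shortest path games with integer lengths in $[-W,W]$ in $O(n^2\log(nW)\log\log n)$ time, whenever the minimizing player has an optimal positional strategy that ends the game. Value iteration takes $O(mn)$ time on these games.
\end{itemize}
These bounds are not strongly polynomial, and they do not improve on Bellman--Ford when $m=O(nB)$. They are consistent with the lower bound of Atalig et al., whose model does not allow an edge to be evaluated at a rounded label.

\subsection{Related Work}

Several ingredients of the algorithm resemble earlier ideas.
\begin{itemize}
\item Dynamic shortest path algorithms for dense graphs, such as that of Probst Gutenberg, Vassilevska Williams, and Wein~\cite{PVW20}, rescan an edge only when a label crosses a multiple of a suitable power of two. They accept an additive error in return, and compute approximate distances for positive lengths. Our distances are exact.
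\item Keeping optimistic estimates in a priority queue, and correcting only the best of them, is the idea of Minoux's accelerated greedy algorithm~\cite{Min78}.
\item Overshooting a slowly changing value, and later retreating, recalls widening and narrowing in program analysis~\cite{CC77}. Those operations generally give up exactness. We never store an overshoot as a label.
\item Bit scaling~\cite{Gab85} also works with prefixes of binary numbers, but it reveals one bit of all lengths at a time. In our algorithm each edge has its own precision, which moves both up and down.
\end{itemize}

\section{Relaxation with Monotone Edge Functions}

Let $G$ be a directed graph with no loops and at most one edge from any vertex to any other. Fix $B\ge1$ and let $\top=2^B-1$. A \emph{label} is an integer in $[0,\top]$. Each edge $e$ has a nondecreasing function $f_e$ from labels to labels, and each vertex $v$ has an initial label $a(v)$. For a single-source problem, we let $\top$ stand for infinity, with $f_e(\top)=\top$, and set $a(v)=\top$ except at the source.

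A labeling $x$ is \emph{feasible} if $x(v)\le a(v)$ for every vertex and $x(v)\le f_e(x(u))$ for every edge $e=u\to v$. The \emph{distance} $d(v)$ is the smallest label obtainable by starting at any vertex with its initial label and applying the functions along a walk to $v$, possibly a walk with no edges. The labeling $d$ is feasible. By induction along walks, it is at least as large as every other feasible labeling.

A cycle is \emph{negative} if, for some vertex on it and some label $x$, applying its functions once around from that vertex turns $x$ into a smaller label. We will use the absence of negative cycles only through the existence of a shortest path forest, in the following form.

\begin{definition}
A labeling $x$ is \emph{grounded} if the vertices can be ordered so that each vertex $v$ either has $x(v)=a(v)$, or has an edge $e=u\to v$ from an earlier vertex with $x(v)=f_e(x(u))$.
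\end{definition}

\begin{lemma}
\label{lem:grounded}
A feasible grounded labeling equals $d$. If there is no negative cycle, then $d$ is grounded.
\end{lemma}

\begin{proof}
Let $x$ be feasible and grounded. Then $x\le d$. By induction along the ordering, each $v$ has either $d(v)\le a(v)=x(v)$ or $d(v)\le f_e(d(u))=f_e(x(u))=x(v)$. So $x=d$.

For the second claim we use the usual argument with parent pointers. Start from $D=a$ and relax edges until no label can be lowered. Throughout, $D\ge d$, and at the end $D$ is feasible, so it ends equal to $d$. The \emph{parent edge} of $v$ is the last edge to have lowered $D[v]$. Because labels only decrease, a parent edge $e=u\to v$ always satisfies $f_e(D[u])\le D[v]$.

Suppose that a relaxation of $e=u\to v$ closes a cycle of parent edges. Just before this step, the path of parent edges from $v$ to $u$ maps $D[v]$ to at most $D[u]$, and $f_e(D[u])<D[v]$. The cycle is therefore negative. So the parent edges form a forest. At the end its roots have $d(v)=a(v)$, and feasibility gives $d(v)=f_e(d(u))$ on its edges. Any ordering with parents before children shows that $d$ is grounded.\qed
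\end{proof}

Our algorithm accesses the functions through one operation.

\begin{definition}
A \emph{probe} of edge $e$ at label $y$ returns the value $c=f_e(y)$ and the largest label $t$ for which $f_e(t)=c$.
\end{definition}

By binary search, a probe takes at most $B+1$ evaluations. It takes two calls if we can also evaluate the inverse $c\mapsto\max\{x\mid f_e(x)\le c\}$. It takes one evaluation if $f_e$ is \emph{strictly increasing}, by which we mean that it increases strictly until it reaches $\top$. In that case $t=y$ when $c<\top$, and $t=\top$ otherwise.

\section{Upper Bound for Monotone Edge Functions}

For $0\le k\le B$, let $\rd{x}{k}=2^k\lfloor x/2^k\rfloor$ be the result of clearing the last $k$ bits of $x$. Each edge will look ahead by clearing some bits of the label of its tail. It can then sleep until that label falls below the rounded value, and each time this happens it clears one more bit. An edge that looks too far ahead may predict a value that its head can never attain, and may hide the edge that the head really needs. To correct this, each vertex regularly restores one bit on the incoming edge with the lowest prediction. The point of the analysis is that false predictions can arise only when some label gains a correct leading bit. This happens at most $nB$ times in the whole graph.

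In detail, the algorithm stores a label $D[v]$ for each vertex, initially $a(v)$, and an integer $k_e$ for each edge, initially zero. To \emph{update} an edge $e=u\to v$, it sets $y_e=\rd{D[u]}{k_e}$, probes $e$ at $y_e$, stores the results as $c_e$ and $t_e$, and marks $e$ as \emph{pending}. It begins by updating every edge. Then it performs $(2B+1)n$ rounds, each consisting of three steps.
\begin{description}
\item[Refine.] For each vertex with incoming edges, choose an incoming edge $e$ that minimizes $c_e$, breaking ties arbitrarily. If $k_e>0$, decrease $k_e$ by one and update~$e$.
\item[Relax.] List the pending edges $e=u\to v$ that have $D[u]\le t_e$. Then, for each listed edge, set $D[v]=\min(D[v],c_e)$ and mark $e$ as no longer pending.
\item[Coarsen.] For each edge $e=u\to v$ with $D[u]<y_e$, increase $k_e$ by one and update~$e$.
\end{description}

\begin{lemma}
\label{lem:invariants}
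At the start of each round, and after each Refine step, $d\le D\le a$ and every edge $e=u\to v$ satisfies:
\begin{enumerate}
\item[(i)] $0\le k_e\le B$ and $y_e=\rd{D[u]}{k_e}$;
\item[(ii)] if $e$ is not pending, then $D[v]\le c_e$.
\end{enumerate}
\end{lemma}

\begin{proof}
When an edge is listed in a Relax step, $y_e\le D[u]\le t_e$, so $c_e=f_e(D[u])\ge f_e(d(u))\ge d(v)$. Thus each change to a label is an ordinary relaxation, and it preserves $d\le D\le a$. If $D[u]$ decreases but stays at least $y_e$, its rounded value is still $y_e$. Otherwise the Coarsen step updates $e$. In that case $y_e>0$, so $k_e$ was less than $B$. This proves~(i). Property~(ii) holds when $e$ stops being pending, and it persists because $D[v]$ cannot increase and $c_e$ changes only in an update.\qed
\end{proof}

The following quantities depend on the true distances, and are used only in the analysis. Let
\[
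r(u)=\min\bigl\{k\bigm|\rd{D[u]}{k}\le d(u)\bigr\}.
\]
This is the number of bits of $D[u]$ that follow its longest common prefix with $d(u)$. It lies between $0$ and $B$ and never increases. It is zero exactly when $D[u]=d(u)$, in which case we call $u$ \emph{settled}.

Call an edge $e=u\to v$ \emph{misleading} if $c_e<d(v)$. Since $d(v)\le f_e(d(u))$, a misleading edge has $y_e<d(u)$. By Lemma~\ref{lem:invariants}, it therefore has $k_e\ge r(u)$ and $k_e\ge1$. Define the \emph{debt} of a misleading edge to be the positive integer $k_e-r(u)+1$, and the debt of any other edge to be zero. The debt of a vertex is the sum of the debts of its incoming edges.

\begin{lemma}
\label{lem:refine}
A Refine step decreases the debt of every vertex whose debt is positive, and leaves the other vertices with no debt.
\end{lemma}

\begin{proof}
The step changes no labels. Decreasing $k_e$ cannot decrease $y_e$ or $c_e$, so no edge becomes misleading. If $v$ has positive debt, then some incoming edge has $c_e<d(v)$, and so does the edge chosen by $v$. That edge has $k_e\ge1$, and $k_e$ is decreased. Its debt either drops by one or becomes zero.\qed
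\end{proof}

\begin{lemma}
\label{lem:coarsen}
If the Relax and Coarsen steps of a round change $r(u)$ from $r$ to $r'$, then they increase the debt of each edge leaving $u$ by at most $2(r-r')$.
\end{lemma}

\begin{proof}
Let $e$ be such an edge. If the Coarsen step does not update $e$, then $k_e$ and $c_e$ are unchanged, and the debt increases by at most $r-r'$.

Otherwise, let $k$ be the old value of $k_e$, and let $x$ and $x'$ be the old and new values of $D[u]$. Then
\[
d(u)\le x'<\rd{x}{k},
\]
so $k<r$. We may assume that $e$ is misleading after its update, as otherwise its debt is zero. Then $r'\le k+1\le r$, and its debt is $k+2-r'\le r-r'+1$. It remains to show that $r'<r$, for then $r-r'+1\le2(r-r')$.

If $r'=r$, then $k=r-1$, and
\[
\rd{x}{r}\le d(u)\le x'<\rd{x}{r-1}\le\rd{x}{r}+2^{r-1}.
\]
Because $\rd{x}{r}$ is a multiple of $2^{r-1}$, this gives $\rd{x'}{r-1}=\rd{x}{r}\le d(u)$. Hence $r'\le r-1$, a contradiction.\qed
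\end{proof}

Call a round \emph{clear} if no vertex has positive debt when it starts. A single vertex might have debt in up to $2nB$ rounds. But the debts of all vertices are driven by the same events, and are paid off in parallel, so the same bound holds for all of them together.

\begin{lemma}
\label{lem:clear}
All but at most $2nB$ rounds are clear.
\end{lemma}

\begin{proof}
Let $X$ be the largest debt of a vertex, and let $R=\sum_u r(u)$. Initially every $k_e$ is zero, so $X=0$, and $R\le nB$. By Lemma~\ref{lem:refine}, a Refine step leaves $X$ at most $\max(X-1,0)$. The edges into any vertex have distinct tails. So, by Lemma~\ref{lem:coarsen}, the rest of the round increases $X$ by at most twice the decrease in $R$. The nonnegative integer $X+2R$ therefore starts at no more than $2nB$, does not increase in any round, and decreases in every round that is not clear.\qed
\end{proof}

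\begin{lemma}
\label{lem:progress}
Suppose that $e=u\to v$ has $d(v)=f_e(d(u))$, and that $u$ is settled at the start of a clear round. Then $v$ is settled at the end of that round.
\end{lemma}

\begin{proof}
Consider the state after the Refine step. By Lemma~\ref{lem:refine}, $e$ is not misleading, so
\[
d(v)\le c_e=f_e(y_e)\le f_e(D[u])=f_e(d(u))=d(v).
\]
Thus $c_e=d(v)=f_e(D[u])$, and $D[u]\le t_e$ by the definition of a probe. If $e$ is pending, the Relax step lowers $D[v]$ to $c_e$. If it is not, then $D[v]\le c_e$ already, by Lemma~\ref{lem:invariants}.\qed
\end{proof}

\begin{theorem}
\label{thm:main}
Let an $n$-vertex graph have nondecreasing edge functions on $B$-bit labels. If there is no negative cycle, or more generally if $d$ is grounded, then the algorithm computes all distances. It makes at most $(5B+3)n^2$ probes. Apart from the probes, it uses $O(m+n)$ space and $O(n^2B)$ elementary steps and operations on priority queues of size less than $n$.

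In particular, $O(n^2B^2)$ evaluations suffice. If the functions are strictly increasing, or their inverses can be evaluated, then $O(n^2B)$ evaluations suffice.
\end{theorem}

\begin{proof}
Fix an ordering that shows $d$ to be grounded. At the start of a clear round, let $v$ be the first unsettled vertex, if there is one. Then $d(v)<D[v]\le a(v)$, so there is an edge $e=u\to v$ from an earlier, settled vertex with $d(v)=f_e(d(u))$. By Lemma~\ref{lem:progress} the round settles $v$. By Lemma~\ref{lem:clear} at least $n$ of the $(2B+1)n$ rounds are clear, so every vertex is settled at the end.

There are $m$ initial probes, and at most $(2B+1)n^2$ probes in Refine steps. The sum $\sum_e k_e$ starts at zero and never exceeds $mB$. Each probe in a Coarsen step increases it by one, and each probe in a Refine step decreases it by one. So the Coarsen steps make at most $(2B+1)n^2+mB$ probes. With $m\le n^2$, the total is at most $(5B+3)n^2$.

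For the implementation, give each vertex three priority queues. One holds its incoming edges with the smallest $c_e$ first. One holds its pending outgoing edges with the largest $t_e$ first. The last holds all of its outgoing edges with the largest $y_e$ first. The edges needed in each step can be taken from the fronts of these queues, with one unsuccessful test per vertex. Each update takes $O(1)$ queue operations, and each relaxation can be charged to the update that made its edge pending.\qed
\end{proof}

The bounds on the work do not depend on $d$ being grounded, and the result can be checked with $m$ more evaluations. If the final labeling is feasible, then it equals $d$. If it is not, then there is a negative cycle.

No algorithm can use $o(n^2)$ evaluations on complete graphs. To see this, give half of the vertices initial label $0$ and the rest initial label $\top$. Let every edge function be the constant $\top$, except that one edge from the first half to the second may map $0$ to $0$. There is no negative cycle, and computing the distances requires searching $\Omega(n^2)$ edges for the exception. Theorem~\ref{thm:main} is therefore tight for dense graphs up to a factor of $O(B^2)$, or $O(B)$ if we count probes.

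The algorithm never compares the labels of different vertices, and it is local. If each edge is probed by its tail, which reports $c_e$ to its head, we obtain a synchronous distance vector protocol that sends $O(n^2B)$ messages of $O(B)$ bits.

\section{Upper Bounds for Partial Orders and Integer Lengths}

Our first application has edge functions that are far from additive. An execution of a concurrent program can be described by an acyclic graph with one path of events for each thread, and with additional edges between threads. Tun\c{c} et al.~\cite{TDCEP24} maintain reachability in such a graph, under insertions and deletions, by storing a suffix-minimum structure for each pair of paths. Their query time is cubic in the number of paths. We keep this representation and replace the query algorithm.

\begin{corollary}
Let the $N$ vertices of a directed acyclic graph be partitioned into $w$ fixed directed paths. Edges between different paths can be inserted and deleted in $O(\log N)$ time, provided that the graph stays acyclic. In $O(w^2\log^2N)$ time, a query can find the first vertex of each path that is reachable from a given vertex.
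\end{corollary}

\begin{proof}
Number the positions on each path from zero, and take $B=\lceil\log_2(N+1)\rceil$, so that $\top$ exceeds every position. Form a complete directed graph whose vertices are the paths. For paths $P\ne Q$, let $f_{P\to Q}(x)$ be the first position of $Q$ entered by an edge that leaves $P$ at position $x$ or later, or $\top$ if there is no such edge. This function is nondecreasing and maps $\top$ to itself. A negative cycle would give a walk from some vertex to an earlier vertex of the same path, which is impossible in an acyclic graph. Give the path of the query vertex the position of that vertex as its initial label, and give the other paths $\top$. The distances are then the positions that the query asks for.

Store the edges from $P$ to $Q$ in a balanced search tree, sorted by the positions of their tails, with each node recording the smallest head position in its subtree. An insertion or deletion takes $O(\log N)$ time. So does a probe: $c$ is a suffix minimum, and if $c<\top$ then $t$ is the last tail position of an edge whose head position is at most $c$. The bound follows from Theorem~\ref{thm:main}, with binary heaps as the priority queues.\qed
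\end{proof}

For numerical lengths we use a word RAM whose words can hold a length or a label. Thorup~\cite{Tho04} gave a deterministic linear-space priority queue for this model that supports insertion, deletion, and finding the minimum in $O(\log\log n)$ time per operation on $n$ integer keys. We represent an integer length $\ell(e)$ by the function
\begin{equation}
\label{eq:clamp}
f_e(x)=\max\bigl(0,\min(\top,x+\ell(e))\bigr).
\end{equation}
A probe takes constant time, since $t=\top$ if $c=\top$, and $t=\min(\top,c-\ell(e))$ otherwise.

\begin{corollary}
\label{cor:integer}
For integer lengths that are at least $-W$, with $W\ge1$, we can deterministically either compute single-source shortest paths or report that a negative cycle exists, in $O(n^2\log(nW)\log\log n)$ time.
\end{corollary}

\begin{proof}
Choose the smallest $B$ with $\top\ge nW$, set $a(v)=\top$ for all $v$, and use the functions~(\ref{eq:clamp}). Suppose that no cycle has negative total length. Let $\delta(v)$ be the minimum length of a walk ending at $v$, so that $-(n-1)W\le\delta(v)\le0$. The labeling $\top+\delta$ is feasible, and a shortest path forest for $\delta$ shows that it is grounded. By Lemma~\ref{lem:grounded} it equals $d$, and by Theorem~\ref{thm:main} it is the final labeling $D$.

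It follows that the reduced lengths $\ell(u\to v)+D[u]-D[v]$ are all nonnegative if no cycle has negative length. They cannot all be nonnegative if some cycle does. We test this condition. When it holds, we finish as in Johnson's method~\cite{Joh77}, by running Dijkstra's algorithm on the reduced lengths in $O(n^2)$ time.\qed
\end{proof}

Unlike the algorithms of~\cite{LMR26,Duo26}, this one detects a negative cycle without exhibiting it.

\section{Upper Bound for Shortest Path Games}

We now allow each vertex to be either \emph{minimizing} or \emph{maximizing}. A minimizing vertex is treated as before. A maximizing vertex $v$ must have at least one incoming edge, and in the definition of feasibility its edge constraints are replaced by the single constraint
\begin{equation}
\label{eq:max}
x(v)\le\max_{e=u\to v}f_e(x(u)).
\end{equation}
The zero labeling is feasible, and so is the pointwise maximum of two feasible labelings. Hence there is a greatest feasible labeling, which we again call $d$.

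A labeling $x$ is now \emph{grounded} if the vertices can be ordered so that each $v$ satisfies one of three conditions:
\begin{itemize}
\item $x(v)=a(v)$;
\item $v$ is minimizing, and $x(v)=f_e(x(u))$ for an edge $e=u\to v$ from an earlier vertex;
\item $v$ is maximizing, all edges into $v$ come from earlier vertices, and (\ref{eq:max}) holds with equality.
\end{itemize}
The induction in Lemma~\ref{lem:grounded} still shows that a feasible grounded labeling equals $d$. When $d$ is grounded, \emph{value iteration}, which recomputes every label from all incoming edges in each round, finds it in $n$ rounds with $O(mn)$ evaluations.

Maximizing vertices need a different rule from minimizing ones, because they must hear from all of their incoming edges. The rule we use makes them wait in proportion to the work that has accumulated.

\begin{theorem}
\label{thm:games}
In a graph with minimizing and maximizing vertices, if $d$ is grounded, it can be computed deterministically with $O(n^2B)$ probes, elementary steps, and priority queue operations.
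\end{theorem}

\begin{proof}
Run the earlier algorithm on the edges that enter minimizing vertices, for rounds numbered $1,\dots,(2B+2)n$. For each edge $e=u\to v$ that enters a maximizing vertex, store a value $o_e$, initially $f_e(a(u))$. Call $e$ \emph{stale} if $D[u]$ has changed since $o_e$ was computed. Each maximizing vertex also stores a round number $\rho(v)$, initially $1$.

In round $j$, we \emph{refresh} each maximizing vertex $v$ that has at most $j-\rho(v)$ stale incoming edges. To do so we recompute $o_e=f_e(D[u])$ for its stale edges, lower $D[v]$ to the largest incoming $o_e$ if that is an improvement, and set $\rho(v)=j$. The tests and evaluations use the state at the start of the round, and the new labels take effect together with those of the Relax step. Always $o_e\ge f_e(d(u))$, so refreshing preserves $D\ge d$.

The differences $j-\rho(v)$ telescope, so the refreshes of one vertex make $O(nB)$ evaluations in total. We keep the values $o_e$ at each maximizing vertex in a priority queue. Each vertex also keeps a list of its non-stale edges to maximizing vertices, and moves them to lists of stale edges at their heads when its label changes. This takes $O(1)$ operations per evaluation. The remaining work is bounded as in Theorem~\ref{thm:main}.

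Define debts only for edges that enter minimizing vertices. Lemmas~\ref{lem:invariants}--\ref{lem:progress} continue to hold for these edges. About the other parts of the graph, their proofs use only that labels decrease in the Relax step and remain at least $d$. In particular, at most $2nB$ rounds are not clear.

Let $z_j$ be the number of vertices that become settled in round $j$, and define
\[
Y_1=0,\qquad Y_{j+1}=\max(0,Y_j+z_j-1).
\]
Then $Y_{j+1}-Y_j\le z_j$, and the inequality is strict whenever $Y_j>0$. Since $\sum_jz_j\le n$, at most $n$ rounds have $Y_j>0$. Also $Y_{i+1}\ge Y_i+z_i-1$ for all $i$. So if $Y_j=0$, then
\begin{equation}
\label{eq:backlog}
z_\rho+z_{\rho+1}+\dots+z_{j-1}\le j-\rho\qquad\text{for every }1\le\rho\le j.
\end{equation}

At least $n$ rounds are clear and have $Y_j=0$. We claim that each of them settles the first unsettled vertex $v$ in an ordering that shows $d$ to be grounded. If $v$ is minimizing, this follows from Lemma~\ref{lem:progress}. If $v$ is maximizing, then the tails of all of its incoming edges are settled. The tail of a stale edge last changed in one of the rounds $\rho(v),\dots,j-1$, and that change settled it. By~(\ref{eq:backlog}), $v$ has at most $j-\rho(v)$ stale edges. It is therefore refreshed, and receives the label $\max_e f_e(d(u))=d(v)$.\qed
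\end{proof}

In a \emph{shortest path game}, two players move a token along the edges of a graph until it reaches a target vertex $s$. The owner of the current vertex chooses the next edge. The minimizer pays the total length of the moves, or $+\infty$ if the game never ends. These games model route planning against an adversary~\cite{Ber19}. With negative lengths, the minimizer may in general need memory, and value iteration may take pseudopolynomial time~\cite{BGHM17}. We consider the case in which she does not need memory. Even then the graph may have negative cycles, for instance cycles from which the maximizer has an expensive exit to $s$. So there may be no potentials that make all lengths nonnegative.

\begin{corollary}
Let a shortest path game have $n$ vertices and integer lengths in $[-W,W]$, with $W\ge1$. Suppose that the minimizer has a positional strategy that, from every starting vertex, forces the token to $s$ and is optimal among all of her strategies. Then the values of all vertices can be computed deterministically in $O(n^2\log(nW)\log\log n)$ time.
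\end{corollary}

\begin{proof}
Remove the edges leaving $s$, and treat $s$ as minimizing. Let $\sigma$ be the assumed strategy, which the algorithm does not need to know. The moves of $\sigma$, together with all moves of the maximizer, form an acyclic graph, since otherwise the maximizer could avoid $s$ forever. The value $\operatorname{val}(v)$ is the length of the longest path from $v$ to $s$ in this graph, so $|\operatorname{val}(v)|\le(n-1)W$. For every move $v\to u$ of the minimizer, $\operatorname{val}(v)\le\ell(v\to u)+\operatorname{val}(u)$, because she could make this move once and then follow~$\sigma$.

Reverse all edges, choose the smallest $B$ with $\top\ge2nW$, and use the functions~(\ref{eq:clamp}). Set $a(s)=nW$, and $a(v)=\top$ for $v\ne s$. At the labeling $nW+\operatorname{val}$, no edge function is affected by the truncation in~(\ref{eq:clamp}). This labeling is feasible, and a topological ordering of the reversed acyclic graph shows that it is grounded. It therefore equals $d$, and Theorem~\ref{thm:games} applies with Thorup's priority queues.\qed
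\end{proof}

\section{Conclusions and Open Problems}

On dense graphs with labels of moderate precision, Bellman--Ford is not optimal among adaptive relaxation algorithms, even when nothing is known about the edges except that they are monotone and form no negative cycle. The ability to evaluate an edge at a rounded label saves nearly a factor of $n$. Addition, potentials, and Dijkstra's algorithm are not needed for this saving.

Our bound does not decrease with the number of edges, because every vertex works in every round. For monotone functions on $O(\log n)$-bit labels, can graphs of bounded degree be handled with $O(n^{2-\varepsilon})$ evaluations, for some $\varepsilon>0$?

We pay one factor of $B$ for the analysis of leading bits, and a second for simulating probes when the functions have flat parts. Can the second factor be removed? If both the functions and their inverses can be evaluated, is there a subcubic bound that does not depend on $B$ at all?

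Finally, our analysis requires each final label to be derived from other final labels without circularity. This fails in discounted problems and in general energy games, where labels reach their values only by passing around cycles many times. Can rounded labels reduce the cost of value iteration in those problems as well?

\begin{thebibliography}{99}

\bibitem{AHSZC24}
S.~Atalig, A.~Hickerson, A.~Srivastav, T.~Zheng, and M.~Chrobak.
Lower bounds for adaptive relaxation-based algorithms for single-source shortest paths.
arXiv:2411.06546, 2024.

\bibitem{BE12}
M.~J. Bannister and D.~Eppstein.
Randomized speedup of the Bellman--Ford algorithm.
In \emph{Proc. ANALCO}, pages 41--47, 2012.

\bibitem{Bel58}
R.~Bellman.
On a routing problem.
\emph{Quarterly of Applied Mathematics}, 16:87--90, 1958.

\bibitem{BNW22}
A.~Bernstein, D.~Nanongkai, and C.~Wulff-Nilsen.
Negative-weight single-source shortest paths in near-linear time.
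In \emph{Proc. FOCS}, pages 600--611, 2022.

\bibitem{Ber19}
D.~P. Bertsekas.
Robust shortest path planning and semicontractive dynamic programming.
\emph{Naval Research Logistics}, 66(1):15--37, 2019.

\bibitem{BGHM17}
T.~Brihaye, G.~Geeraerts, A.~Haddad, and B.~Monmege.
Pseudopolynomial iterative algorithm to solve total-payoff games and min-cost reachability games.
\emph{Acta Informatica}, 54(1):85--125, 2017.

\bibitem{CC77}
P.~Cousot and R.~Cousot.
Abstract interpretation: a unified lattice model for static analysis of programs by construction or approximation of fixpoints.
In \emph{Proc. POPL}, pages 238--252, 1977.

\bibitem{Dre69}
S.~E. Dreyfus.
An appraisal of some shortest-path algorithms.
\emph{Operations Research}, 17(3):395--412, 1969.

\bibitem{Duo26}
K.~Duong.
Size-sensitive padded decompositions for faster deterministic negative-weight shortest paths.
arXiv:2609.05590, 2026.

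\bibitem{Epp23}
D.~Eppstein.
Lower bounds for non-adaptive shortest path relaxation.
arXiv:2305.09230, 2023.

\bibitem{Fin24}
J.~T. Fineman.
Single-source shortest paths with negative real weights in $\tilde O(mn^{8/9})$ time.
In \emph{Proc. STOC}, 2024.

\bibitem{FF62}
L.~R. Ford, Jr. and D.~R. Fulkerson.
\emph{Flows in Networks}.
Princeton University Press, 1962.

\bibitem{Gab85}
H.~N. Gabow.
Scaling algorithms for network problems.
\emph{Journal of Computer and System Sciences}, 31(2):148--168, 1985.

\bibitem{Gol95}
A.~V. Goldberg.
Scaling algorithms for the shortest paths problem.
\emph{SIAM Journal on Computing}, 24(3):494--504, 1995.

\bibitem{HLLZ26}
I.~M. Hair, G.~Z. Li, J.~Li, and J.~Zhang.
Bellman-Ford in almost-linear time.
arXiv:2607.19346, 2026.

\bibitem{HK24}
J.~Hu and L.~Kozma.
Non-adaptive Bellman-Ford: Yen's improvement is optimal.
arXiv:2402.10343, 2024.

\bibitem{Joh77}
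D.~B. Johnson.
Efficient algorithms for shortest paths in sparse networks.
\emph{Journal of the ACM}, 24(1):1--13, 1977.

\bibitem{KS26}
S.~Khanna and J.~Song.
An $n^{2+o(1)}$ time algorithm for single-source negative weight shortest paths.
arXiv:2602.16638, 2026.

\bibitem{LLZ26}
G.~Z. Li, J.~Li, and J.~Zhang.
Bellman-Ford in almost-linear time for dense graphs.
arXiv:2602.16153, 2026.

\bibitem{LMR26}
J.~Li, C.~Mowry, and S.~Rao.
Faster negative-weight shortest paths and directed low-diameter decompositions.
In \emph{Proc. SODA}, 2026.

\bibitem{Min76}
M.~Minoux.
Structures alg\'ebriques g\'en\'eralis\'ees des probl\`emes de cheminement dans les graphes.
\emph{RAIRO Recherche Op\'erationnelle}, 10(6):33--62, 1976.

\bibitem{Min78}
M.~Minoux.
Accelerated greedy algorithms for maximizing submodular set functions.
In \emph{Optimization Techniques}, pages 234--243. Springer, 1978.

\bibitem{Moo59}
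E.~F. Moore.
The shortest path through a maze.
In \emph{Proc. Internat. Sympos. Switching Theory 1957, Part II}, pages 285--292. Harvard University Press, 1959.

\bibitem{PVW20}
M.~Probst Gutenberg, V.~Vassilevska Williams, and N.~Wein.
New algorithms and hardness for incremental single-source shortest paths in directed graphs.
arXiv:2001.10751, 2020.

\bibitem{Sob05}
J.~L. Sobrinho.
An algebraic theory of dynamic network routing.
\emph{IEEE/ACM Transactions on Networking}, 13(5):1160--1173, 2005.

\bibitem{Tho04}
M.~Thorup.
Integer priority queues with decrease key in constant time and the single source shortest paths problem.
\emph{Journal of Computer and System Sciences}, 69(3):330--353, 2004.

\bibitem{TDCEP24}
H.~C. Tun\c{c}, A.~P. Deshmukh, B.~\c{C}irisci, C.~Enea, and A.~Pavlogiannis.
CSSTs: a dynamic data structure for partial orders in concurrent execution analysis.
arXiv:2403.17818, 2024.

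\bibitem{Yen75}
J.~Y. Yen.
\emph{Shortest Path Network Problems}.
Verlag Anton Hain, 1975.

\end{thebibliography}

\end{document}
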